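\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\WW}{\mathbb W}
\newcommand{\Mc}{\mathcal M}\newcommand{\Dc}{\mathcal D}\newcommand{\Qc}{\mathcal Q}
\newcommand{\Hc}{\mathcal H}\newcommand{\Lc}{\mathcal L}\newcommand{\Xc}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\row}{\operatorname{row}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[2]{\medskip\noindent{\bf Step~#1:} #2\\}

\title[Van Hove's kinetic equation in an interacting medium]{Van Hove's kinetic equation:\\ derivation for a particle in an interacting medium}
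\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a quantum particle on $\Z^d$, $d\ge2$, coupled with strength $\lambda$ to an infinite many-body system at thermal equilibrium, whose own interaction is fixed. For a generic dispersion relation of the particle, we prove that its phase-space distribution follows, on times $t\sim\lambda^{-2}$, the linear Boltzmann equation given by van Hove's dynamic structure factor. The medium only needs to be spatially ergodic and to satisfy a fourth-moment bound at equal times. This includes every translation-invariant finite-range quantum spin system at high temperature. No decay of time correlations is assumed, and no noise is added to the dynamics. Genericity means that the hopping amplitudes receive a random perturbation, arbitrarily small and independent of $\lambda$, and the convergence holds in probability.

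The proof uses no correlation function of order higher than four. The equilibrium condition provides a finite trace, in which unitarity propagates a second-order approximation of the dynamics. Loss of memory comes from phase mixing: shifts of order $\lambda^2$ hardly change the law of the dispersion relation, but act on the collisions as independent random phases.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
Consider a quantum particle with position $x\in\Z^d$ and momentum $p\in\T^d=(\R/2\pi\Z)^d$, moving through an infinite homogeneous medium at inverse temperature $\beta$. The joint evolution is generated by
\begin{equation}\label{eq:H}
H_\lambda=\e(p)+L+\lambda\Phi_x\qquad\text{on }\ell^2(\Z^d)\otimes\Hc,
\end{equation}
where $\e$ is the dispersion relation of the particle, $L$ generates the dynamics of the medium, and $\Phi_y$ is an observable of the medium at site $y$. One may think of a Heisenberg magnet, with $\Phi_y$ a component of the spin at $y$.

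Van Hove's theory of neutron scattering~\cite{vH} predicts that for small $\lambda$ the particle sees the medium only through its \emph{dynamic structure factor} $S(dk,d\omega)$, the space-time Fourier transform of the two-point function of $\Phi$. In the variables $\tau=\lambda^2t$ and $X=\lambda^2x$, its distribution should solve
\begin{equation}\label{eq:Bol}
\partial_\tau F+\nabla\e(p)\cdot\nabla_XF=\Lc^*F,\qquad \Lc f(p):=\int(f(q)-f(p))\,R(p,dq),
\end{equation}
with the collision kernel
\begin{equation}\label{eq:vH}
Rf(p):=\int f(q)R(p,dq)=2\pi\int f(p-k)\,\delta\big(\e(p-k)+\omega-\e(p)\big)\,S(dk,d\omega).
\end{equation}
The interest of this prediction is that the medium may be strongly interacting.

Rigorous derivations for a dynamical thermal medium have relied on its being free. Erd\H os~\cite{E02} treated a free phonon field, and De Roeck, Fr\"ohlich and Kupiainen~\cite{DF,DK} proved diffusion for heavy particles in free fields. For a confined system, Davies' weak-coupling theory~\cite{Dav} is applied to quasi-free reservoirs or under assumptions on multi-time correlations; see~\cite{DJP} for a recent survey. The passage from an ideal bath to an interacting one is singled out in~\cite[Section~1.2]{E10} as a major increase in difficulty. To our knowledge, \eqref{eq:Bol} has not been derived for any non-integrable Hamiltonian medium at fixed density and fixed interaction. The obstacle is that Duhamel expansions involve time correlations of all orders, whereas for such media even the decay in time of the two-point function is unknown.

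We show here that no such information is needed if the dispersion relation is generic.

\subsection{Assumptions on the medium}
The medium is described in the representation of its equilibrium state. We are given a von Neumann algebra $\mathfrak A$ on a separable Hilbert space $\Hc$, with a cyclic and separating unit vector $\Omega$, and we write $\langle A\rangle:=\langle\Omega,A\Omega\rangle$. Space and time translations form a strongly continuous unitary representation $(y,t)\mapsto e^{-iy\cdot K+itL}$ of $\Z^d\times\R$, which fixes $\Omega$ and preserves $\mathfrak A$ by conjugation. For $\Phi=\Phi^*\in\mathfrak A$, set
\[\Phi_y:=e^{-iy\cdot K}\Phi e^{iy\cdot K},\qquad\Phi(f):=\sum_yf(y)\Phi_y,\quad f\in\ell^1(\Z^d).\]
The structure factor $S$ is the joint spectral measure of $(K,L)$ in the vector $\Phi\Omega$. We assume:
\begin{enumerate}[(H1)]
\item \emph{Equilibrium:} the state is KMS at some $\beta\in[0,\infty)$, that is, the modular operator of $\Omega$ is $e^{-\beta L}$.
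\item \emph{Spatial ergodicity:} the only vectors fixed by all the $e^{-iy\cdot K}$ are the multiples of $\Omega$.
\item \emph{Equal-time clustering:} $\langle|\Phi(f)|^4\rangle\le C\|f\|_{\ell^2}^4$ for all $f\in\ell^1(\Z^d)$.
\end{enumerate}

\begin{rem}[Examples]
By the cumulant expansion, (H3) holds if $\langle\Phi\rangle=0$ and the equal-time truncated correlations of orders two and four are summable. Thus (H1)--(H3) hold for any centered local observable in any translation-invariant KMS state of a spin system with exponentially decaying correlations. For every translation-invariant finite-range interaction, this decay holds above a threshold temperature; the same is true for the even observables of lattice fermions~\cite{KGKRE}. In particular, the Heisenberg and Hubbard models are covered at high temperature, for any fixed value of their couplings.
\end{rem}

\subsection{Generic dispersion relations}
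Let $(\phi_n)_n$ be the real trigonometric basis of $\T^d$, made of the functions $\cos(y\cdot p)$ and $\sin(y\cdot p)$. Our last assumption is:
\begin{enumerate}[(H1)]\setcounter{enumi}{3}
\item $\e=\e_0+\sum_n\sigma_n\zeta_n\phi_n$, where $\e_0\in C^1(\T^d;\R)$, all $\sigma_n>0$, $\sum_n\sigma_n\|\phi_n\|_{C^1}<\infty$, and the $\zeta_n$ are i.i.d.\ real random variables with a bounded, compactly supported density.
\end{enumerate}
We write $\PP,\E$ for the law of $\e$ and its expectation. The $\sigma_n$ can be as small, and can decay as fast, as one wishes. For instance, $\e$ can be analytic and arbitrarily close to the nearest-neighbor band. It is drawn once, independently of $\lambda$, and each realization of~\eqref{eq:H} is autonomous and translation invariant.

Since $S$ is only known to be a finite measure, formula~\eqref{eq:vH} needs an interpretation. We use the finite-time golden rule,
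\begin{equation}\label{eq:RT}
R_Tf(p):=\int f(p-k)\,\mathsf F_T\big(\e(p-k)+\omega-\e(p)\big)\,S(dk,d\omega),\qquad\mathsf F_T(t):=\frac1T\Big|\int_0^Te^{ist}ds\Big|^2.
\end{equation}

\subsection{Main result}
The phase-space distribution is tested with the observables $O_\lambda:=e^{i\lambda^2\xi\cdot x}f(p)$, where $\xi\in\R^d$ and $f\in C(\T^d)$.

\begin{theor}\label{th:main}
Let $d\ge2$ and assume (H1)--(H4).
\begin{enumerate}[(i)]
\item There is a positive kernel $R(p,dq)$, depending measurably on $\e$, such that $R_Tf\to Rf$ in $L^1(\PP\otimes dp)$ as $T\uparrow\infty$, for all bounded measurable $f$. Almost surely, the measure $e^{-\beta\e(p)}dp\,R(p,dq)$ is finite and symmetric.
\item Let $\gamma_\lambda$ be density matrices on $\ell^2(\Z^d)$, not depending on $\e$, whose momentum distributions have uniformly integrable densities. Assume that for some probability measure $F_0$ on $\R^d\times\T^d$ and all $\xi,f$,
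\[\lim_{\lambda\downarrow0}\Tr(\gamma_\lambda O_\lambda)=\int e^{i\xi\cdot X}f(p)\,F_0(dX,dp).\]
Then, for all $\tau\ge0$ and all $\xi,f$, with $t=\lambda^{-2}\tau$,
\[\lim_{\lambda\downarrow0}\E\,\Big|\Tr\Big(\big(\gamma_\lambda\otimes|\Omega\rangle\langle\Omega|\big)e^{itH_\lambda}O_\lambda e^{-itH_\lambda}\Big)-\int e^{i\xi\cdot X}f(p)\,F_\tau(dX,dp)\Big|=0,\]
where $F_\tau$ is the solution of~\eqref{eq:Bol} with initial datum $F_0$.
\end{enumerate}
\end{theor}

Here $F_\tau$ is understood as the law of $(X_0+\int_0^\tau\nabla\e(p_{\tau'})d\tau',\,p_\tau)$, where $(X_0,p_0)$ has law $F_0$ and $(p_\tau)$ is the jump process with rates $R$. This process does not explode for almost every $p_0$: by~(i), its jump chain has a finite invariant measure, so Poincar\'e recurrence applies. The symmetry in~(i) is detailed balance for the Gibbs distribution of the particle at the temperature of the medium.

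The proof has three ingredients, which are explained in Section~\ref{sec:strategy}:
\begin{enumerate}[---]
\item \emph{A finite trace.} Adding the energy of the medium as a variable turns the KMS condition into cyclicity of a trace. Products of observables at different times are then controlled by H\"older's inequality.
\item \emph{Second-order approximation and unitarity.} Averaging over finitely many hopping amplitudes bounds the first two Dyson terms. A sewing argument shows that these two terms determine the dynamics.
\item \emph{Random phases.} Averaging over the remaining amplitudes shows that future collisions are orthogonal to every bounded observable built from past ones.
\end{enumerate}

\begin{rem}[Scope and limitations]
The theorem says nothing about one prescribed dispersion relation, such as the exact nearest-neighbor band. The perturbation in (H4) involves all Fourier modes, so the hopping amplitudes are complex and of infinite range. We obtain no rate of convergence. Unbounded couplings, ground states, and initial data that concentrate in momentum are not treated.
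\end{rem}

\begin{rem}[Related work]
Linear Boltzmann equations are known for static random potentials~\cite{Sp,EY,Chen} and for potentials that are Markovian in time~\cite{BPR}. For interacting media, kinetic limits have been obtained when the density~\cite{BGS} or the interaction~\cite{MNST} tends to zero.

Several of our tools come from elsewhere. The multiplicative sewing argument is that of~\cite{FPM}; see~\cite{DS} for noncommutative rough paths. Gubinelli and Sanjay~\cite{GS} used sewing to avoid diagrams in the weak-coupling limit of the periodic Lorentz gas, and Hern\'andez~\cite{Her} concatenated short-time approximations for random potentials. Lemma~\ref{lem:two} is a parameter-averaging argument in the spirit of~\cite{Kau}. The emergence of non-crossing diagrams at weak coupling is discussed in~\cite{ALV}, and the production of freeness from little randomness in~\cite{TCSV,AF}. Lemma~\ref{lem:mom} uses the operator approach to graph sums of~\cite{MS} and color coding~\cite{AYZ}.
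\end{rem}

\section{Strategy of the proof}\label{sec:strategy}
We first rewrite the problem at fixed total momentum. The two subsections that follow are informal and are not used in the proofs.

\subsection{Fiber reformulation}\label{sec:fiber}
The unitary map $\psi\mapsto\sum_xe^{-ix\cdot(P-K)}\psi(x)$ identifies $\ell^2(\Z^d)\otimes\Hc$ with $L^2(\T^d,dP;\Hc)$. It sends $p$ to $P-K$ and $\Phi_x$ to $\Phi$. We add a real parameter $E$ to the Hamiltonian, which only changes a phase, and set in the fiber $(P,E)$
\[p:=P-K,\qquad u:=E+L,\qquad H_0:=\e(p)+u,\qquad H:=H_0+\lambda\Phi.\]
The operator $u$ plays the role of the energy of the medium.

Conjugation by $e^{i\lambda^2\xi\cdot x}$ replaces $\e(p)$ by $\e(p+\lambda^2\xi)=\e(p)+\lambda^2h(p)+o(\lambda^2)$, uniformly, where $h:=\xi\cdot\nabla\e$. Up to $o(1)$, the trace in Theorem~\ref{th:main}(ii) is therefore
\begin{equation}\label{eq:fiber}
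\int g_\lambda(P)\,\big\langle e^{-it(H+\lambda^2h(p))}\Omega,\ f(p)\,e^{-itH}\Omega\big\rangle\,dP,
\end{equation}
where $g_\lambda$ is defined by $\int g_\lambda\varphi=\Tr(\gamma_\lambda e^{i\lambda^2\xi\cdot x}\varphi(p))$. If $n_\lambda$ is the momentum density of $\gamma_\lambda$, then $|g_\lambda|^2\le n_\lambda\,n_\lambda(\cdot+\lambda^2\xi)$. Hence $(g_\lambda)$ is uniformly integrable.

\subsection{Formal derivation}
Let $V(s)$ be the interaction transported by $H_0$. For an interval $I$ of macroscopic times, let $W_I$ and $\WW_I$ be the first and second iterated integrals of $\lambda V$ over $\lambda^{-2}I$. We expect $W_I\sim|I|^{1/2}$ and $\WW_I\sim|I|$, as for a Brownian motion. If the remaining Dyson terms are $o(|I|)$, then a function $F$ of $(p,u)$ changes during $I$ by
\begin{equation}\label{eq:incr}
\mathcal I_I(F):=i[W_I,F]+W_IFW_I-\WW_I^*F-F\WW_I
\end{equation}
up to $o(|I|)$. In a medium at equilibrium, the first term averages to zero and the others give $|I|\Lc F$. The difficulty is that the first term is the largest one, and that earlier collisions have correlated the medium with the particle.

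\subsection{Shifts of the dispersion as random phases}
Replacing $\e$ by $\e+\lambda^2\varphi$, with $\varphi$ a trigonometric polynomial, changes its law by $o(1)$ in total variation. On the other hand, it conjugates the interaction at macroscopic time $\tau$ by $e^{i\tau\varphi(p)}$. Since $\lambda\downarrow0$ first, $\varphi$ may take large independent values on small cubes of momentum space. Then $W_I$ becomes a random matrix indexed by these cubes, with operator entries. Its moments are dominated by walks around trees, and the random phases force the two passages along an edge to occur at nearly the same time. A collision in the future has no partner in the past, so the first term in~\eqref{eq:incr} disappears. This is the only step that needs all the amplitudes $\zeta_n$.

\subsection*{Notation}
\begin{enumerate}[---]
\item The measure $dp$ is normalized, and $|p-p'|$ is the distance on $\T^d$. We fix a deterministic bound $\bar\e$ on $\|\e\|_{L^\infty}$.
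\item For $\delta\in\{1,\frac12,\frac14,\ldots\}$, $\Qc_\delta$ is the partition of $\T^d$ into dyadic cubes of side $2\pi\delta$. We set $\Pi_a:=1_a(p)$.
\item Constants in $\lesssim$ may depend on $d$, on the medium, on the law of $\e$, on $\xi$, and, except in Lemma~\ref{lem:cut}, on the cutoff $M$ below. They never depend on $\lambda$.
\end{enumerate}

\section{Reduction to a finite trace}

\subsection{Energy cutoff}
For $M$ large, in particular $M\ge2\bar\e+4$, set
\[e_M:=1_{[-M,M]}(u),\qquad\Psi:=e_M\Phi e_M,\qquad H':=H_0+\lambda\Psi.\]

\begin{lem}\label{lem:cut}
For $\lambda\le1$, $t\ge0$, and in every fiber with $|E|\le1$,
\[\|(e^{-itH}-e^{-itH'})\Omega\|\lesssim\lambda+\lambda^2t/M.\]
The same holds when $\lambda^2h(p)$ is added to both Hamiltonians.
\end{lem}

\begin{proof}
We absorb $\lambda^2h$ into $H_0$. Then $H_0\Omega=E_0\Omega$ with $|E_0|\lesssim1$. Let $\Pi,\Pi'$ be the spectral projections of $H,H'$ on $[E_0-1,E_0+1]$. By conservation of energy, both evolved vectors $\psi$ satisfy
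\begin{equation}\label{eq:energy}
\|(H_0-E_0)\psi\|\le2\lambda\|\Phi\|.
\end{equation}
They thus lie within $O(\lambda)$ of the ranges of both $\Pi$ and $\Pi'$. On the range of $1-e_M$ we have $|H_0-E_0|\ge M/2$. This gives $(1-e_M)\Pi'=0$ and
\[\tfrac M2\|(1-e_M)\Pi\|\le\|(1-e_M)(H-E_0-\lambda\Phi)\Pi\|\le\|(1-e_M)\Pi\|+\lambda\|\Phi\|.\]
Hence $\Pi(H-H')\Pi'=\lambda\Pi(1-e_M)\Phi\Pi'$ has norm $O(\lambda^2/M)$. It remains to apply Duhamel's formula to $\Pi(e^{-itH}-e^{-itH'})\Pi'$.
\end{proof}

\subsection{The trace}
On $L^2(\T^d\times\R;\Hc)$, let $\mathcal N$ be the von Neumann algebra generated by $\mathfrak A$ and the bounded functions of $(p,u)$. Its elements act fiberwise. It is the crossed product of $\mathfrak A$ by space-time translations, with implementing unitaries $e^{iy\cdot p+itu}$. We use two classical facts.
\begin{enumerate}[---]
\item The dual weight of the invariant state $\langle\cdot\rangle$ is $X\mapsto\int\langle X(P,E)\rangle\,dPdE$. It is faithful, normal and semifinite. Its modular group fixes the implementing unitaries and restricts on $\mathfrak A$ to the modular group of the state; see~\cite{Haa} and~\cite[Chapter~X]{Tak}.
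\item If the modular group of such a weight is conjugation by $D^{it}$, with $D>0$ affiliated with the algebra, then the weight perturbed by the density $D^{-1}$ is a trace; see~\cite[Section~VIII.3]{Tak}.
\end{enumerate}
By (H1), the second fact applies with $D=e^{-\beta u}$. Consequently the algebra $\Mc:=e_M\mathcal Ne_M$ has the faithful normal tracial state
\[\tr X:=\int\langle X(P,E)\rangle\,dP\,\mu(dE),\qquad\mu(dE):=\frac{1_{[-M,M]}(E)\,e^{\beta E}dE}{\int_{-M}^Me^{\beta E'}dE'}.\]
From now on all operators are restricted to the range of $e_M$. In particular $H_0,\Psi\in\Mc$.

The map $X\mapsto X(P,E)\Omega$ embeds $L^2(\Mc)$ isometrically into $L^2(dP\otimes\mu;\Hc)$. Left and right multiplication by $F(p,u)$ become $F(P-K,E+L)$ and $F(P,E)$, respectively. We write $\Dc\subset\Mc$ for the algebra of bounded functions of $(p,u)$. The conditional expectation onto $\Dc$ sends $X$ to the function $\mathsf EX:(P,E)\mapsto\langle X(P,E)\rangle$.

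We set $\|X\|_r:=(\tr|X|^r)^{1/r}$ and $\nn X_r:=(\E\|X\|_r^r)^{1/r}$. Both families of norms satisfy H\"older's inequality and the usual interpolation inequality. By Duhamel's formula, $\|e^{iX}-e^{iY}\|_r\le\|X-Y\|_r$ for self-adjoint $X,Y$. Assumption (H3) is used only through the next lemma.

\begin{lem}\label{lem:block}
We have $S(dk,\R)\lesssim dk$, and $\|\Pi_a\Psi\Pi_b\|_4^4\lesssim\delta^{3d}$ for all $a,b\in\Qc_\delta$.
\end{lem}

\begin{proof}
With $\hat f(k)=\sum_yf(y)e^{-iy\cdot k}$ we have $\Phi(f)\Omega=\hat f(K)\Phi\Omega$, so the first claim follows from $\|\Phi(f)\Omega\|\lesssim\|f\|_{\ell^2}$. Next, choose $\hat f$ smooth and equal to $1$ on $b-a$, with $\|f\|_{\ell^2}^2\lesssim\delta^d$. Put $Y=\Phi(f)$ and $Q=\Pi_ae_M$. The above embedding shows that $\Pi_a\Psi\Pi_b=QYe_M\Pi_b$. Hence
\[\|\Pi_a\Psi\Pi_b\|_4^4\le\tr\big((QYY^*Q)^2\big)\le\tr\big(Q(YY^*)^2Q\big)=\delta^d\langle|Y^*|^4\rangle\lesssim\delta^{3d}.\qedhere\]
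\end{proof}

\section{Averaging over the dispersion relation}
Set $V(s):=e^{isH_0}\Psi e^{-isH_0}$. This section contains the estimates that replace decay in time.

\subsection{Two-point estimates}
For a bounded function $b(p,p')$, write $b\circ X$ for the action of $b$ on $X\in L^2(\Mc)$, where $p$ and $p'$ stand for left and right multiplication by the momentum. In the embedding, this is multiplication by $b(P-K,P)$.

\begin{lem}\label{lem:two}
For $b_s(p,p')$ deterministic, bounded, and compactly supported in $s$,
\begin{equation}\label{eq:two}
\nn{\textstyle\int b_s\circ V(s)\,ds}_2^2\lesssim\iiint\frac{|b_s(p,p')|^2}{|p-p'|}\,dp\,dp'\,ds.
\end{equation}
Moreover, if $Y$ is random with $\nn Y_2<\infty$, then as $T\uparrow\infty$,
\begin{equation}\label{eq:erg}
\nn{\textstyle\frac1T\int_0^Te^{isH_0}Ye^{-isH_0}ds-\mathsf EY}_2\to0.
\end{equation}
\end{lem}

\begin{proof}
One of the functions $\cos p_l,\sin p_l$ differs by at least $c|p-p'|$ at $p$ and $p'$. Therefore $\e(p)-\e(p')$ has a density bounded by $C|p-p'|^{-1}$. The left side of~\eqref{eq:two} is at most
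\[\int\E\Big|\int b_s(P-k,P)\,e^{is(\e(P-k)+\omega-\e(P))}ds\Big|^2S(dk,d\omega)\,dP.\]
We conclude by Plancherel's theorem and Lemma~\ref{lem:block}.

In the embedding, the commutator with $H_0$ is $\e(P-K)+L-\e(P)$. For a fixed vector, Fubini's theorem shows that almost surely its spectral measure gives no mass to the set where this operator vanishes and $K\ne0$. By separability, almost surely the whole kernel of this operator lies in $\{K=0\}$. By (H2), the projection onto the kernel is then $\mathsf E$. Now~\eqref{eq:erg} follows from the mean ergodic theorem and dominated convergence.
\end{proof}

\subsection{Four-point estimate}
Here and below, the letter $x$ denotes an element of $\Dc$.

\begin{lem}\label{lem:four}
Let $A,A',B\subset\T^d$ be Borel sets with $\operatorname{dist}(B,A\cup A')\ge\varrho$, where $0<\varrho\le1$. Let $x\in\Dc$ be a deterministic contraction, $T\ge1$, $D\subset[0,T]^2$ a Borel set, and $\delta\ge1/T$ dyadic. For $b\in\Qc_\delta$ set
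\[X_b:=\iint_D\Pi_AV(s)\,x\,\Pi_{B\cap b}\,V(s-w)\Pi_{A'}\,ds\,dw.\]
Then
\[\sum_{a,b\in\Qc_\delta}\nn{\Pi_aX_b\Pi_a}_2^2\lesssim\varrho^{-C}\iint_D\Big(\delta+T\min(\delta,w^{-1})^2\Big)ds\,dw.\]
\end{lem}

For $\delta=1$ there is only one cube, and the lemma bounds the full norm.

\begin{proof}
Let $\zeta'$ be the vector of those $\zeta_n$ for which $\phi_n$ has degree at most $3$, and let $\Gamma(p)$ be the corresponding vector $(\sigma_n\phi_n(p))_n$. We condition on the other amplitudes and use almost orthogonality in $\zeta'$.

\step1{Decomposition.}
Let $\delta_*$ be the largest dyadic number not exceeding $1/T$, and $\delta_n$ the largest one not exceeding $\min(\delta,\frac1{n+1})$. Fix $c,c'\in\Qc_{\delta_*}$ and $b\in\Qc_\delta$. Then $\Pi_cX_b\Pi_{c'}$ is the sum, over integers $m,n\ge0$ and cubes $g\in\Qc_{\delta_n}$ contained in $b$, of
\[X_{mng}:=\iint_{D_{mn}}\Pi_{A\cap c}\,e^{isH_0}\,\Psi\,x\,e^{-iwH_0}\Pi_{B\cap g}\,\Psi\,e^{-i(s-w)H_0}\,\Pi_{A'\cap c'}\,ds\,dw,\]
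where $D_{mn}:=D\cap([m,m+1)\times[n,n+1))$. Discarding empty sets, choose points $p\in A\cap c$, $p'\in A'\cap c'$ and $q_g\in B\cap g$. The variable $\zeta'$ appears only in the three exponentials. By the choice of the sizes of the cubes, the Fourier transform of $\zeta'\mapsto X_{mng}$ is supported within distance $O(1)$ of
\[y_{mng}:=m\big(\Gamma(p)-\Gamma(p')\big)-n\big(\Gamma(q_g)-\Gamma(p')\big).\]

\step2{Each of these supports meets at most $C\varrho^{-C}\min(T,|p-p'|^{-1})$ others.}
Suppose $|y_{mng}-y_{\tilde m\tilde n\tilde g}|\lesssim1$, and write $q=q_g$, $\tilde q=q_{\tilde g}$. Every trigonometric polynomial $\varphi$ of degree at most $3$ with bounded coefficients then satisfies
\[\big|(m-\tilde m)(\varphi(p)-\varphi(p'))-n(\varphi(q)-\varphi(p'))+\tilde n(\varphi(\tilde q)-\varphi(p'))\big|\lesssim1.\]
Let $G(k):=\big(\sum_l(1-\cos(k_l-p_l))\big)\big(\sum_l(1-\cos(k_l-p_l'))\big)$. It vanishes at $p,p'$, and $G\gtrsim\varrho^4$ on $B$. The choices $\varphi=G$ and $\varphi=Ge^{ik_l}$ give
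\[|nG(q)-\tilde nG(\tilde q)|\lesssim1,\qquad\tilde nG(\tilde q)|q-\tilde q|\lesssim1.\]
Thus $(1+\tilde n)|q-\tilde q|\lesssim\varrho^{-4}$, and then $|n-\tilde n|\lesssim\varrho^{-8}$. Finally, $\varphi=e^{ik_l}$ gives $|m-\tilde m||p-p'|\lesssim\varrho^{-8}$. Since $\tilde m\le T$ and $\tilde g\subset b$, the count follows.

\step3{Summation.}
Choose a Schwartz function $\varpi$ with compactly supported Fourier transform such that $|\varpi|^2$ dominates the density of $\zeta'$. Multiplication by $\varpi$ enlarges the supports by $O(1)$. Plancherel's theorem and Step~2 therefore bound the conditional expectation of $\|\Pi_cX_b\Pi_{c'}\|_2^2$ by
\[C\varrho^{-C}\min(T,|p-p'|^{-1})\int|\varpi|^2\sum_{m,n}\iint_{D_{mn}}\sum_{g\subset b}\|\Pi_c\Psi v_w\Pi_g\Psi\Pi_{c'}\|_2^2\,ds\,dw\,d\zeta',\]
where $v_w:=xe^{-iwH_0}\Pi_B\in\Dc$ is a contraction. We claim that for dyadic $\eta\ge\delta_*$ and $\eta':=\max(\eta,\delta_n)$,
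\begin{equation}\label{eq:near}
\sum_{c,c':\,|p-p'|\le C\eta}\ \sum_{g\in\Qc_{\delta_n}}\|\Pi_c\Psi v_w\Pi_g\Psi\Pi_{c'}\|_2^2\lesssim\eta'^{\,d}.
\end{equation}
Group the triples $(c,g,c')$ according to the cubes $(\bar c,\bar g,\bar c')$ of $\Qc_{\eta'}$ that contain them. There are $O(\eta'^{-2d})$ groups. The sum over one group is at most the average, over independent signs, of $\|\Pi_{\bar c}\Psi v_w(\sum_{g\subset\bar g}\pm\Pi_g)\Psi\Pi_{\bar c'}\|_2^2$. By H\"older's inequality and Lemma~\ref{lem:block}, this is at most
\[\|\Pi_{\bar c}\Psi\Pi_{\bar g}\|_4^2\,\|\Pi_{\bar g}\Psi\Pi_{\bar c'}\|_4^2\lesssim\eta'^{\,3d},\]
which proves~\eqref{eq:near}. We now sum over $b$, and over the pairs $c,c'$ lying in a common cube of $\Qc_\delta$, sorted by dyadic distance. Since $d\ge2$,
\[\sum_{\delta_*\le\eta\le\delta}\eta^{-1}(\eta^d+\delta_n^d)\lesssim\delta+T\delta_n^2,\]
and the lemma follows.
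\end{proof}

\section{Second-order approximation of the dynamics}

\subsection{The first two Dyson terms}
For a bounded interval $I$ and $x\in\Dc$, define
\[W_I:=\lambda\int_{\lambda^{-2}I}V(s)\,ds,\qquad\WW_I[x]:=\lambda^2\iint_{s,s'\in\lambda^{-2}I,\ s'<s}V(s)\,x\,V(s')\,ds\,ds',\]
and $\WW_I:=\WW_I[1]$. Note that $W_IxW_I=\WW_I[x]+\WW_I[x^*]^*$.

\begin{prop}\label{prop:rough}
There is $\alpha\in(1,\frac32]$ such that the following holds for every bounded interval $I$ and every fixed deterministic contraction $x\in\Dc$.
\begin{enumerate}[(i)]
\item $\nn{W_I}_{2\alpha}^2+\nn{\WW_I[x]}_\alpha\lesssim|I|$.
\item There is a random function $\Sigma[x]$ of $(p,u)$, independent of $\lambda$ and $I$, such that $\nn{\Sigma[x]}_1<\infty$ and $\mathsf E\WW_I[x]\to|I|\Sigma[x]$ in $\nn\cdot_1$. If $I_1,\ldots,I_{2^n}$ are the consecutive intervals of an equal subdivision of $I$, then
\[\lim_{n\uparrow\infty}\limsup_{\lambda\downarrow0}\ \nn{\WW_I[x]-\textstyle\sum_{l<l'}W_{I_{l'}}xW_{I_l}-|I|\Sigma[x]}_1=0.\]
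\item For every $\kappa>0$ we can write $W_I=W'+W''$ with $\nn{W''}_2\le\kappa$ and
\[\limsup_{\lambda\downarrow0}\sum_{a,b\in\Qc_\delta}\nn{\Pi_aW'\Pi_b}_4^4\le C_{\kappa,I}\,\delta\qquad\text{for all dyadic }\delta.\]
\end{enumerate}
\end{prop}

\begin{proof}
Conjugation by $e^{isH_0}$ preserves the trace and fixes $\Dc$, so we may take $I=[0,\lambda^2T]$.

\step1{Dyadic estimate.}
Call $(A,B)$ a Whitney pair of generation $j\ge2$ if $A,B\in\Qc_{2^{-j}}$ have disjoint closures while the closures of their parents meet. The sets $A\times B$ partition the complement of the diagonal, and $|p-p'|$ is of order $2^{-j}$ on them. Let $V_j(s):=\sum\Pi_AV(s)\Pi_B$, summed over generation $j$. By Lemma~\ref{lem:block}, $\|V_j(s)\|_2^2\lesssim2^{-jd}$ and $V=\sum_jV_j$ in $L^2(\Mc)$.

For $\ell\ge1$ and an integer $n\ge1$, consider the sum over $n$ squares
\[Q^{jk}_{\ell,n}:=\sum_{l=0}^{n-1}\int_{(2l+1)\ell}^{(2l+2)\ell}\int_{2l\ell}^{(2l+1)\ell}V_j(s)\,x\,V_k(s')\,ds'\,ds,\]
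and let $m=\max(j,k)$. The Cauchy--Schwarz inequality and~\eqref{eq:two} give
\[\nn{Q^{jk}_{\ell,n}}_1\lesssim2^{-(j+k)(d-1)/2}\,n\ell.\]
Next, $Q^{jk}_{\ell,n}$ is a sum of $O(2^{2dm})$ terms to which Lemma~\ref{lem:four} applies, with $\delta=1$, $\varrho\gtrsim2^{-m}$ and total time $2n\ell$. The domain has area $n\ell^2$, and its section at fixed $w=s-s'\in[0,2\ell]$ has length at most $nw$. Therefore
\[\nn{Q^{jk}_{\ell,n}}_2\lesssim2^{Cm}\,n\ell\,(n^{-1}+\ell^{-1/2})^{1/2}.\]
Interpolating with $\alpha>1$ close enough to $1$, we find $c>0$ such that
\begin{equation}\label{eq:level}
\nn{Q^{jk}_{\ell,n}}_\alpha\lesssim2^{-cm}\,n\ell\,(n^{-c}+\ell^{-c}).
\end{equation}

\step2{Proof of (i).}
Bisect the triangle $\{0<s'<s<T\}$ repeatedly into one square and two triangles, until the triangles have side less than $2$. The squares of the $l$-th bisection contribute $\sum_{j,k}Q^{jk}_{\ell,n}$ with $\ell=2^{-l}T\ge1$ and $n=2^{l-1}$. The bounds~\eqref{eq:level} sum over $j,k,l$ to $O(T)$. The remaining triangles contribute $O(T)$ in operator norm. This bounds $\WW_I[x]$, and the bound on $W_I$ follows from $W_I^2=\WW_I+\WW_I^*$.

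\step3{Proof of (ii).}
The sum $\sum_{l<l'}W_{I_{l'}}xW_{I_l}$ is the contribution of the squares of the first $n$ bisections. Let $\mathcal R_n$ be the rest of $\WW_I[x]$, an integral over $2^n$ triangles. By Step~2 and the bound on $\|V_j\|_2$, its components satisfy $\nn{\mathcal R_n^{jk}}_1\lesssim2^{-c\max(j,k)}|I|$, uniformly in $n$ and $\lambda$. It is thus enough to treat a fixed pair $(j,k)$.

Let $w_0\ge1$. By Lemma~\ref{lem:four}, the region $s-s'>w_0$ contributes at most $C_{jk}|I|(2^{-n}+w_0^{-1})^{1/2}$ to $\nn{\mathcal R_n^{jk}}_2$. Up to $O(\lambda^22^nw_0^2)$, the region $s-s'\le w_0$ contributes
\[\lambda^2\int_0^Te^{isH_0}Y_{w_0}e^{-isH_0}ds,\qquad Y_{w_0}:=\int_0^{w_0}V_j(0)\,x\,V_k(-w)\,dw.\]
Hence~\eqref{eq:erg} yields
\[\limsup_{\lambda\downarrow0}\nn{\mathcal R_n^{jk}-|I|\,\mathsf EY_{w_0}}_1\le C_{jk}|I|(2^{-n}+w_0^{-1})^{1/2}.\]
Comparing two values of $w_0$ and letting $n\uparrow\infty$, we see that $\mathsf EY_{w_0}$ is Cauchy as $w_0\uparrow\infty$. Define $\Sigma[x]$ as the sum of its limits over $j,k$. This proves the displayed claim in~(ii).

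Finally, $\mathsf EQ^{jk}_{\ell,n}=n\,\mathsf EQ^{jk}_{\ell,1}$. Letting $n\uparrow\infty$ in~\eqref{eq:level} gives $\sum_{j,k}\nn{\mathsf EQ^{jk}_{\ell,1}}_1\lesssim\ell^{1-c}$. So $\mathsf E\sum_{l<l'}W_{I_{l'}}xW_{I_l}\to0$ for each fixed subdivision, and $\mathsf E\WW_I[x]\to|I|\Sigma[x]$ follows.

\step4{Proof of (iii).}
Let $W'$ be the part of $W_I$ coming from the generations $j\le j_0$. By~\eqref{eq:two}, $\nn{W''}_2\le\kappa$ for $j_0$ large. By the triangle inequality we may consider a single Whitney pair $(A,B)$. With $A'=A$, $x=1$ and $D=\{0\le w\le s\le T\}$ in Lemma~\ref{lem:four}, we have
\[\|\Pi_a\Pi_AW_I\Pi_B\Pi_b\|_4^4=\lambda^4\|\Pi_a(X_b+X_b^*)\Pi_a\|_2^2.\]
The expectation of the sum over $a,b$ is therefore at most $C_{j_0}\lambda^4T^2\delta$.
\end{proof}

\subsection{Error estimates by unitarity}
Let $U_I$ be the unitary propagator of the time-dependent Hamiltonian $\lambda V(s)$ over $\lambda^{-2}I$, and let $U_I^h$ be that of $\lambda V(s)+\lambda^2h(p)$. Write $\WW_I=\frac12W_I^2+iA_I$, with $A_I$ self-adjoint. Our approximation is the unitary
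\[\tilde U_I:=\exp(-iW_I-iA_I).\]
In the next statement and its proof, $O(\cdot)$ refers to the norm $\nn\cdot_1$.

\begin{prop}\label{prop:sew}
For $|I|\le1$ and every random contraction $F\in\Dc$, with the notation~\eqref{eq:incr},
\begin{gather}
U_I=\tilde U_I+O(|I|^\alpha),\qquad U^h_I=e^{-i|I|h}\tilde U_I+O(|I|^\alpha),\label{eq:sew}\\
(U_I^h)^*FU_I=F+i|I|hF+\mathcal I_I(F)+O(|I|^\alpha).\label{eq:local}
\end{gather}
\end{prop}

\begin{proof}
Let $r=2\alpha\in(2,3]$, and let primes on exponents denote conjugates. Note that $\alpha'\ge r$.

\step1{Expansion of $\tilde U_I$.}
We drop the index $I$ and write $\tilde U-1=Y+Z$, where
\[Y:=e^{-iW}-1,\qquad Z:=-i\int_0^1e^{-it(W+A)}Ae^{-i(1-t)W}dt.\]
For real $t$ we have
\[|e^{-it}-1+it+\tfrac12t^2|\lesssim|t|^r,\qquad|e^{-it}-1+it|\lesssim|t|^{r-1},\qquad|e^{-it}-1|^{\alpha'}\lesssim|t|^r.\]
By Proposition~\ref{prop:rough}(i), it follows that $Y=-iW-\frac12W^2+O(|I|^\alpha)$ and
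\[\nn Y_r\lesssim|I|^{1/2},\qquad\nn{Y+iW}_{r'}\lesssim|I|^{\alpha-1/2},\qquad\nn Y_{\alpha'}\lesssim|I|^{\alpha-1}.\]
Also $\nn Z_\alpha\lesssim|I|$ and $\|Z\|\le2$, so that $\nn Z_{\alpha'}\lesssim|I|^{\alpha-1}$. The same bounds hold for $(tW,tA)$ with $0\le t\le1$. Thus both exponentials in the formula for $Z$ are within $C|I|^{\alpha-1}$ of $1$ in $\nn\cdot_{\alpha'}$, and $Z=-iA+O(|I|^\alpha)$. Using H\"older's inequality again, we obtain for $|I'|=|I|$ and any random contraction $F$,
\begin{equation}\label{eq:taylor}
\tilde U_I=1-iW_I-\WW_I+O(|I|^\alpha),\qquad(\tilde U_{I'}-1)F(\tilde U_I-1)=-W_{I'}FW_I+O(|I|^\alpha).
\end{equation}
The second relation also holds with $(\tilde U_{I'},W_{I'})$ replaced by $(\tilde U_{I'}^*,-W_{I'})$.

\step2{Sewing.}
If $I_1,I_2$ are the two halves of $I$, then $W_I=W_{I_1}+W_{I_2}$ and $\WW_I=\WW_{I_1}+\WW_{I_2}+W_{I_2}W_{I_1}$. So~\eqref{eq:taylor} gives $\tilde U_{I_2}\tilde U_{I_1}=\tilde U_I+O(|I|^\alpha)$. Consider the ordered product of the $\tilde U$'s over the subdivision of $I$ into $2^n$ equal intervals. All factors are unitary, so the products for $n$ and $n+1$ differ by $O(2^{n(1-\alpha)}|I|^\alpha)$. This is summable in $n$. For fixed $\lambda$ the products converge to $U_I$, because $V$ is bounded. This proves the first part of~\eqref{eq:sew}.

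In particular, $U_I=1+O(|I|^{1/2})$. Duhamel's formula then gives $U_I^h=U_I-i|I|h+O(|I|^{3/2})$. The other claims follow from this and~\eqref{eq:taylor}.
\end{proof}

\section{Loss of memory}
We now prove that future collisions are orthogonal to the past.

\begin{defin}
A \emph{word before time $\tau$} is a family, indexed by $\lambda$, of the form
\[X=x_0\,e^{it_1W_{J_1}}x_1\cdots e^{it_mW_{J_m}}x_m.\]
The integer $m\ge0$, the reals $t_l$ and the intervals $J_l\subset[0,\tau]$ are fixed. The $x_l\in\Dc$ are deterministic contractions, which may depend on $\lambda$.
\end{defin}

\begin{prop}\label{prop:mem}
If $X$ is a word before time $\tau$ and $J_0\subset[\tau,\infty)$ is a bounded interval, then $\E|\tr(XW_{J_0})|\to0$ as $\lambda\downarrow0$.
\end{prop}

\subsection{Matrices with random phases}
Fix $\delta$ and an integer $N\ge1$. Let $\nu$ be the Fej\'er probability measure of order $N$ on $[-\pi,\pi]$. Its density with respect to $\frac{d\theta}{2\pi}$ is at most $N$, and
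\[\int\theta^2d\nu\lesssim N^{-1},\qquad\int e^{in\theta}d\nu=0\quad\text{for }|n|\ge N.\]
Let $(\theta_a)_{a\in\Qc_\delta}$ be i.i.d.\ with law $\nu$ and independent of $\e$. We write $\E_\theta$ for the expectation over them.

Equip $\Xc:=\Qc_\delta\times[-\pi,\pi]$ with the product $dz$ of counting measure and $\nu$. A \emph{kernel} is a bounded measurable map $k:\Xc^2\to\Mc$ such that $k((a,\theta),(b,\theta'))$ lies in $\Pi_a\Mc\Pi_b$ and vanishes for $a=b$. We associate with it the random operator
\[k[\theta]:=\sum_{a\ne b}k\big((a,\theta_a),(b,\theta_b)\big)\]
and three norms. First, $|k|_\infty:=\sup\|k(z,z')\|$. Second, $|k|_{\rm op}$ is the norm of the integral operator on $L^2(\Xc;L^2(\Mc))$ given by left multiplication by $k$. Third,
\[|k|_2^2:=\max\Big(\sup_z\Big\|\int k(z,z')k(z,z')^*dz'\Big\|,\ \sup_{z'}\Big\|\int k(z,z')^*k(z,z')\,dz\Big\|\Big).\]

For a partition $\pi$ of $\Z/n\Z$, let $v_l$ be the block containing $l$, so that $v_0,\ldots,v_n=v_0$ is a closed walk. Sorting terms according to which cubes coincide, we get
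\begin{equation}\label{eq:mom}
\E_\theta\tr\big(k_n[\theta]\cdots k_1[\theta]\big)=\sum_\pi\mathfrak m_\pi,\qquad\mathfrak m_\pi:=\int^*\tr\big(k_n(z_{v_n},z_{v_{n-1}})\cdots k_1(z_{v_1},z_{v_0})\big)\prod_{v\in\pi}dz_v,
\end{equation}
where the star means that different blocks have different cubes. We call $\pi$ a \emph{tree} if the walk goes around a tree, using each edge exactly twice. There are at most $2^n$ such partitions, and each has $\frac n2+1$ blocks.

\begin{lem}\label{lem:mom}
If $\pi$ is a tree, then $|\mathfrak m_\pi|\le|\pi|^{|\pi|}\prod_l|k_l|_2$. Otherwise, $|\mathfrak m_\pi|\le|\pi|^{|\pi|}\prod_l|k_l|_{\star_l}$ for some choice of $\star_l\in\{2,\infty,{\rm op}\}$ with at least one $\star_l\ne2$.
\end{lem}

\begin{proof}
We may assume that $v_l\ne v_{l-1}$ for all $l$, since otherwise $\mathfrak m_\pi=0$.

\step1{Bound along the walk.}
Color the cubes independently and uniformly by the blocks of $\pi$. The indicator that the cubes of the $z_v$ are distinct equals $|\pi|^{|\pi|}$ times the probability that, for each $v$, the cube of $z_v$ has color $v$. For a fixed coloring, this is a separate restriction on each variable, which does not increase any of the three norms. It therefore suffices to bound the integral without the star.

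Let $\mathcal V_l$ be the set of blocks that occur both in $v_0,\ldots,v_l$ and in $v_l,\ldots,v_n$. We define $f_l\in L^2(\Xc^{\mathcal V_l};L^2(\Mc))$ inductively. Set $f_0(a,\theta):=\Pi_a$, which has norm $1$. Let $f_l$ be $k_l(z_{v_l},z_{v_{l-1}})f_{l-1}$, integrated over $z_{v_{l-1}}$ if $v_{l-1}\notin\mathcal V_l$. The integral to be bounded is $\langle f_0,f_n\rangle$. The map $f_{l-1}\mapsto f_l$ is of one of four types:
\[\begin{array}{l|c|c|c}
\text{step}&v_l\text{ occurred before}&v_{l-1}\text{ occurs again}&\text{norm at most}\\\hline
\text{opening}&\text{no}&\text{yes}&|k_l|_2\\
\text{closing}&\text{yes}&\text{no}&|k_l|_2\\
\text{passing}&\text{no}&\text{no}&|k_l|_{\rm op}\\
\text{linking}&\text{yes}&\text{yes}&|k_l|_\infty
\end{array}\]
Indeed, with the other variables frozen, these maps are a column operator, a row operator, the integral operator, and a multiplication operator, respectively. A tree has only opening and closing steps, which gives the first claim.

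\step2{Partitions that are not trees.}
By cyclicity of the trace, the walk may be started anywhere. Assume that for every starting point all steps are opening or closing. We must show that $\pi$ is a tree.

Regard the target of an opening step as a child of its source. It suffices to show that each closing step goes to the parent of the current block. Consider the first one that does not. Until then, the blocks that have been visited and not yet left by a closing step form the path from $v_0$ to the current block. So the target $v$ is an ancestor of the current block other than its parent. Let $v'$ be the child of $v$ on this path. It was last left by an opening step, so it is visited again after the present step. The walk thus has the form $\ldots v\,v'\ldots v\ldots v'\ldots$. If we start it at this last visit to $v'$, then the step from $v$ to $v'$ is linking. This contradicts the assumption.
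\end{proof}

\subsection{Proof of Proposition~\ref{prop:mem}}
Below, $J$ ranges over $J_0,\ldots,J_m$, and constants may depend on the word and on $J_0$. For a family $Z=(Z^J)_J$ of self-adjoint operators, let $\Xi(Z)$ be the expression $\tr(XW_{J_0})$ with each $W_J$ replaced by $Z^J$. Words are contractions and are Lipschitz for $\|\cdot\|_1$, so they are $\frac12$-H\"older from $\|\cdot\|_1$ to $\|\cdot\|_2$. Hence, whenever $\nn{Z^{J_0}}_2\lesssim1$,
\begin{equation}\label{eq:cont}
\E|\Xi(Z)-\Xi(\tilde Z)|\lesssim\mathsf d+\mathsf d^{1/2},\qquad\mathsf d:=\max_J\nn{Z^J-\tilde Z^J}_1.
\end{equation}
Since $\nn{W_I}_2\lesssim|I|^{1/2}$, we may assume that all endpoints are dyadic rationals and that $J_0$ is at positive distance from the other intervals. As $\Xi(W)$ is bounded in $L^2(\PP)$, it suffices to show that $\E\min(1,|\Xi(W)|)\to0$.

Let $\Delta$ be a small dyadic time step, set $I_n:=[n\Delta,(n+1)\Delta]$, and let $\eta>0$. Throughout the proof, $o(1)$ refers to the limits
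\[\lambda\downarrow0,\quad\text{then }\delta\downarrow0,\quad\text{then }\Delta\downarrow0,\quad\text{then }\eta\downarrow0,\]
with $N$ fixed. The norms $\nn\cdot$ now include the average over $\theta$.

\step1{Insertion of the phases.}
Put $\theta(p):=\sum_a\theta_a1_a(p)$. Replacing each $1_a$ by a real trigonometric polynomial close to it in $L^2$, we obtain trigonometric polynomials $\varphi_\theta$ with $\|\varphi_\theta-\theta/\Delta\|_{L^2}^2\le1/N$ for all values of the $\theta_a$. Let $W^\theta_J$ be the operator $W_J$ for the dispersion $\e+\lambda^2\varphi_\theta$, that is,
\[W_J^\theta=\lambda\int_{\lambda^{-2}J}e^{i\lambda^2s\varphi_\theta(p)}V(s)e^{-i\lambda^2s\varphi_\theta(p)}ds.\]
This change of dispersion shifts finitely many $\zeta_n$ by $O(\lambda^2)$. Since translations are continuous in $L^1$, it changes the law of $\e$ by $o(1)$ in total variation. Thus
\begin{equation}\label{eq:TV}
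\E\min(1,|\Xi(W)|)=\E\,\E_\theta\min(1,|\Xi(W^\theta)|)+o(1).
\end{equation}
For $\lambda^2s\in I_n\subset J$ we have $|\lambda^2s\varphi_\theta-n\theta|\lesssim|\varphi_\theta-\theta/\Delta|+|\theta|$. Since $|p-p'|^{-1}$ is integrable, \eqref{eq:two} gives $\nn{W_J^\theta}_2\lesssim1$ and
\begin{equation}\label{eq:riem}
\nn{W_J^\theta-\textstyle\sum_{I_n\subset J}e^{in\theta(p)}W_{I_n}e^{-in\theta(p)}}_2\lesssim N^{-1/2}.
\end{equation}

\step2{Truncation of the increments and of the entries.}
Define
\[Y_n':=W_{I_n}1_{\{|W_{I_n}|\le\eta\}},\qquad Y_n:=Y_n'-\sum_a\Pi_aY_n'\Pi_a,\]
and consider the kernels
\[k^J\big((a,\theta),(b,\theta')\big):=\sum_{I_n\subset J}e^{in(\theta-\theta')}\Pi_aY_n\Pi_b.\]
By Proposition~\ref{prop:rough}(i),
\begin{equation}\label{eq:lind}
\sum_{I_n\subset J}\Big(\nn{W_{I_n}-Y_n'}_1+\nn{W_{I_n}-Y_n'}_2^2\Big)\le C_\eta\Delta^{\alpha-1}=o(1).
\end{equation}
By~\eqref{eq:two}, $\nn{\sum_a\Pi_aW_{I_n}\Pi_a}_2^2\lesssim\delta\Delta$. Therefore the sum in~\eqref{eq:riem} equals $k^J[\theta]+o(1)$ in $\nn\cdot_1$.

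Let $k_>^J:=k^J1_{\{|k^J|>\eta\}}$, defined pointwise on $\Xc^2$. Both $k^J$ and $k^J_>$ depend on the phases only through $\theta-\theta'$, and both satisfy $k(z,z')^*=k(z',z)$. For such a kernel, set
\[\row(k):=\sum_{a,b}\int(kk^*)\big((a,\theta),(b,\theta')\big)\,\frac{d\theta'}{2\pi}.\]
This operator does not depend on $\theta$ and commutes with every $\Pi_a$. Moreover, $\E_\theta\|k[\theta]\|_2^2\le N\tr\row(k)$. We claim that
\begin{equation}\label{eq:rows}
\E\tr\row(k^J)\lesssim1,\qquad\E\tr\row(k_>^J)=o(1).
\end{equation}
The first bound follows from Parseval's identity, $\tr\row(k^J)=\sum_n\|Y_n\|_2^2$.

For the second, let $B,B'\in\Mc$ with $\|B'\|\le\eta/2$, and put $Q=1_{\{|B|>\eta\}}$. Then $\|B'Q\|_2\le\frac12\|BQ\|_2$, whence $\|BQ\|_2\le2\|B-B'\|_2$. Decompose $W_{I_n}=W_n'+W_n''$ as in Proposition~\ref{prop:rough}(iii). Let $B'_{nab}$ be $\Pi_aW_n'\Pi_b$ with its singular values above $\eta\Delta/(2|J|)$ removed, so that
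\[\|\Pi_aW_n'\Pi_b-B'_{nab}\|_2^2\le C_{\eta,\Delta}\|\Pi_aW'_n\Pi_b\|_4^4.\]
Apply the above inequality to the entries of $k^J$, with $B'=\sum_ne^{in(\theta-\theta')}B'_{nab}$. By Parseval's identity and~\eqref{eq:lind},
\[\limsup_{\lambda\downarrow0}\E\tr\row(k_>^J)\le C_\eta\Delta^{\alpha-1}+C\kappa^2/\Delta+C_{\kappa,\eta,\Delta}\,\delta.\]
Letting $\delta\downarrow0$ and then $\kappa\downarrow0$ proves~\eqref{eq:rows}.

\step3{Truncation of the rows.}
Define a projection $e$, which commutes with every $\Pi_a$, and new kernels by
\[e:=1_{[0,1]}\Big(\sum_J\big(N^{-2}\row(k^J)+\eta^{-2}\row(k_>^J)\big)\Big),\qquad\hat k^J:=e(k^J-k^J_>)e.\]
Put $Z^J:=\hat k^J[\theta]$. By~\eqref{eq:rows}, $\E\tr(1-e)\lesssim N^{-2}+o(1)$. We also have $\|B-eBe\|_1\le2(\tr(1-e))^{1/2}\|B\|_2$ for all $B$. Together with Step~2 and~\eqref{eq:riem}, this gives
\begin{equation}\label{eq:WZ}
\nn{W_J^\theta-Z^J}_1\lesssim N^{-1/2}+o(1).
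\end{equation}
The new kernels obey the deterministic bounds
\begin{equation}\label{eq:norms}
|\hat k^J|_2,\ |ek^Je|_2\le N^{3/2},\qquad|ek_>^Je|_2\le N^{1/2}\eta,\qquad|\hat k^J|_\infty\le\eta,\qquad|\hat k^J|_{\rm op}\le3N\eta.
\end{equation}
All but the last follow from the definitions and the bound $N$ on the density of $\nu$. To prove the last one, note that if $\nu$ is replaced by $\frac{d\theta}{2\pi}$, then $k^J$ acts as the Fourier multiplier $(Y_n)_n$, of norm at most $2\eta$. Hence $|k^J|_{\rm op}\le2N\eta$. Next, the nonzero singular values of an entry $B$ of $k_>^J$ are at least $\eta$, so polar decomposition gives
\[|\langle\psi,B\psi'\rangle|\le\eta^{-1}\|B^*\psi\|_2\|B\psi'\|_2\qquad\text{for }\psi,\psi'\in L^2(\Mc).\]
Integrating this and using $e\row(k^J_>)e\le\eta^2$, we get $|ek_>^Je|_{\rm op}\le N\eta$.

\step4{Proof that $\E_\theta\Xi(Z)=o(1)$, uniformly in $\e$.}
By Lemma~\ref{lem:mom} and~\eqref{eq:norms}, for even $n$,
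\[\E_\theta\|Z^J\|_n^n\le2^n(\tfrac n2+1)^{\frac n2+1}N^{3n/2}+C_{n,N}\,\eta.\]
Replace each exponential in $\Xi(Z)$ by its Taylor polynomial of degree $j-1$. For large $j$, H\"older's inequality shows that $\E_\theta\Xi(Z)$ changes by at most $(C_Nj)^{j/2}/j!+o(1)$, and the first term tends to zero as $j\uparrow\infty$. It thus suffices to treat a monomial of fixed degree $n$ in which $Z^{J_0}$ appears exactly once.

We absorb the contractions $x_l$ into the kernels and use~\eqref{eq:mom}. Partitions that are not trees contribute $O_{n,N}(\eta)$. In a tree we may replace each $\hat k^J$ by $ek^Je$, again at cost $O_{n,N}(\eta)$. We then expand the Fourier sums, so that step $l$ carries a factor $e^{in_l(\theta_{v_l}-\theta_{v_{l-1}})}$. The integral over the phase of a block $v$ vanishes unless
\[\Big|\sum_{l:\,v_l=v}n_l-\sum_{l:\,v_{l-1}=v}n_l\Big|<N.\]
Let $l_0$ be the step associated with $J_0$, and let $l_1$ be the other step along the same edge of the tree. Summing the constraints over the blocks on one side of this edge gives $|n_{l_0}-n_{l_1}|<nN$. But $I_{n_{l_0}}\subset J_0$, while $I_{n_{l_1}}$ lies in one of the other intervals. So $|n_{l_0}-n_{l_1}|\gtrsim1/\Delta$, and all these terms vanish for small $\Delta$.

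\step5{Concentration and conclusion.}
Let $Z^{J,a}$ be $Z^J$ with $\theta_a$ resampled. Only the row and the column of $a$ change, so
\[\|Z^J-Z^{J,a}\|_1\le2\delta^{d/2}\|\Pi_a(Z^J-Z^{J,a})\|_2.\]
Since $\E_\theta\|Z^J\|_2^2\le N^3$, we obtain $\sum_a\E_\theta\|Z^J-Z^{J,a}\|_1^2\lesssim\delta^dN^3$. For $\Lambda\ge1$, replace the factor $Z^{J_0}$ in $\Xi(Z)$ by $\Lambda\sin(Z^{J_0}/\Lambda)$. The mean error is at most $N^3/\Lambda$, and the new functional is $O(\Lambda)$-Lipschitz for $\|\cdot\|_1$. The Efron--Stein inequality then gives
\[\E_\theta|\Xi(Z)-\E_\theta\Xi(Z)|\lesssim N^3/\Lambda+\Lambda(\delta^dN^3)^{1/2},\]
which is $o(1)$ for $\Lambda=\delta^{-d/4}$. With Step~4, this shows that $\E\,\E_\theta|\Xi(Z)|=o(1)$. By~\eqref{eq:cont}, \eqref{eq:TV} and~\eqref{eq:WZ},
\[\limsup_{\lambda\downarrow0}\E\min(1,|\Xi(W)|)\lesssim N^{-1/4}.\]
Since $N$ is arbitrary, the proposition follows.\qed

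\subsection{Application to the dynamics}
Call a \emph{polynomial before time $\tau$} a finite linear combination of words before $\tau$ whose coefficients are bounded functions of $\e$, independent of $\lambda$. These form a $*$-algebra of uniformly bounded families. We say that a family $(X_\lambda)$ is \emph{$\tau$-adapted} if, for every $\kappa>0$, some such polynomial $(Y_\lambda)$ satisfies $\limsup_{\lambda\downarrow0}\nn{X_\lambda-Y_\lambda}_2\le\kappa$.

By the Cauchy--Schwarz inequality, Proposition~\ref{prop:mem} extends to all $\tau$-adapted $X$. The product of two adapted families is adapted if one of them is uniformly bounded. We write $\Dc_\PP$ for the space of bounded measurable functions of $(\e,p,u)$ that do not depend on $\lambda$. Its elements are adapted.

\begin{lem}\label{lem:adapt}
The families $U_{[0,\tau]}$ and $U^h_{[0,\tau]}$ are $\tau$-adapted. If $\rho$ is uniformly bounded and $\tau$-adapted, if $I\subset[\tau,\infty)$ is a bounded interval, and if $F\in\Dc_\PP$, then
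\[\lim_{\lambda\downarrow0}\E\Big|\tr\big(\rho\,\mathcal I_I(F)\big)-\tr\Big(\rho\big(\mathsf E(W_IFW_I)-F\,\mathsf E(W_I^2)\big)\Big)\Big|=0.\]
\end{lem}

\begin{proof}
Let $J\subset[0,\tau]$. By Proposition~\ref{prop:rough}(i), $\Lambda\sin(W_J/\Lambda)\to W_J$ in $\nn\cdot_2$ as $\Lambda\uparrow\infty$, uniformly in $\lambda$. So $W_J$ is adapted. By Proposition~\ref{prop:rough}(ii), $W_J+A_J$ can then be approximated in $\limsup_\lambda\nn\cdot_1$ by self-adjoint polynomials $Y$. Each $e^{-iY}$ is adapted, by its power series. On unitaries, the norms $\nn\cdot_1$ and $\nn\cdot_2$ give the same notion of approximation, so $\tilde U_J$ is adapted. Applying~\eqref{eq:sew} on a fine subdivision of $[0,\tau]$ proves the first claim.

For the second claim, Proposition~\ref{prop:mem} gives $\tr(\rho[W_I,F])=\tr([F,\rho]W_I)\to0$ in $L^1(\PP)$. For a subdivision of $I$ and $l<l'$, the family $xW_{I_l}\rho$ is adapted at the left endpoint of $I_{l'}$. Hence $\tr(\rho W_{I_{l'}}xW_{I_l})\to0$ as well. By Proposition~\ref{prop:rough}(ii), it follows that for deterministic $x\in\Dc$,
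\[\tr\big(\rho(\WW_I[x]-\mathsf E\WW_I[x])\big)\to0\qquad\text{in }L^1(\PP).\]
The same holds for $\WW_I[x]^*$, by complex conjugation. We apply this with $\rho F$ and $F\rho$ in place of $\rho$, and use $\WW_I+\WW_I^*=W_I^2$. This handles the last two terms of~\eqref{eq:incr}. It also handles $W_IFW_I$ when $F$ is a finite combination of deterministic elements with bounded random coefficients. The general case follows by density, since
\begin{equation}\label{eq:dens}
\nn{W_IFW_I}_1\le\nn{W_I}_{2\alpha}^2\nn F_{\alpha'}\lesssim|I|\,\nn F_{\alpha'}.\qedhere
\end{equation}
\end{proof}

\section{Kinetic limit}

\subsection{The collision kernel}
Fix a Lipschitz function $\chi:\R\to[0,1]$, equal to $1$ on $[-\bar\e-2,\bar\e+2]$ and supported in $[-\bar\e-3,\bar\e+3]$.

\begin{lem}\label{lem:kernel}
Theorem~\ref{th:main}(i) holds. Moreover, let $G$ be a bounded measurable function of $(\e,p)$, and set $F=G(p)\chi(H_0)$. Then
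\[\mathsf E(W_IFW_I)-F\,\mathsf E(W_I^2)\to|I|\,\chi(H_0)\,\Lc G\qquad\text{in }\nn\cdot_1.\]
\end{lem}

\begin{proof}
Let $T=\lambda^{-2}|I|$, and abbreviate $\vartheta:=\e(P-k)+\omega-\e(P)$. For any $F\in\Dc_\PP$, the spectral theorem gives
\begin{equation}\label{eq:EWW}
\mathsf E(W_IFW_I)(P,E)=|I|\int1_{\{|E+\omega|\le M\}}F(P-k,E+\omega)\,\mathsf F_T(\vartheta)\,S(dk,d\omega).
\end{equation}
If $|\e(P)+E|\le\bar\e+3$, then the indicator can vanish only where $|\vartheta|\ge1$. There $\mathsf F_T\le4/T$, so the indicator can be removed at cost $O(1/T)$.

Take $F=f(p)$ and $|E|\le1$. Proposition~\ref{prop:rough}(ii) shows that $R_Tf$ converges in $L^1(\PP\otimes dp)$ for deterministic bounded $f$. By~\eqref{eq:dens}, the convergence extends to bounded random $f$, and the limit satisfies $\|Rf\|_{L^1}\lesssim\|f\|_{L^{\alpha'}}$. The map $R$ is positive, is continuous under bounded pointwise convergence, and commutes with multiplication by functions of $\e$. It is therefore given by a kernel $R(p,dq)$, with $R1\in L^1(\PP\otimes dp)$.

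The KMS condition gives $S(-dk,-d\omega)=e^{-\beta\omega}S(dk,d\omega)$. A change of variables then yields, for continuous $f,g$,
\[\int e^{-\beta\e}g\,R_Tf=\int e^{-\beta\e(P)}f(P)g(P-k)\,e^{-\beta\vartheta}\,\mathsf F_T(\vartheta)\,S(dk,d\omega)\,dP.\]
We have $\mathsf F_T(\vartheta)\le4T^{-1/3}$ for $|\vartheta|\ge T^{-1/3}$, the measure $e^{-\beta\omega}S$ is finite, and $R_T1$ is bounded in $L^1$. So the factor $e^{-\beta\vartheta}$ can be dropped in the limit. This proves the symmetry.

Finally, take $F=G(p)\chi(H_0)$ in~\eqref{eq:EWW}. The integrand contains $\chi(\e(P)+E+\vartheta)$, and the indicator equals $1$ wherever this factor is nonzero. By the same concentration of $\mathsf F_T$, the factor can be replaced by $\chi(\e(P)+E)$. Thus $\mathsf E(W_IFW_I)\to|I|\chi(H_0)RG$. By the first paragraph, $F\,\mathsf E(W_I^2)\to|I|F\,R1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
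It remains to prove~(ii). Fix $\tau,\xi,f$, and define in terms of the jump process
\[G_s(p):=\mathbf E_{p_0=p}\Big[f(p_s)\exp\Big(i\int_0^sh(p_{s'})\,ds'\Big)\Big].\]
For almost every $(\e,p)$, this solves the backward equation $\partial_sG_s=(\Lc+ih)G_s$, with $|G_s|\le\|f\|_\infty$. Since $|\Lc G_s|\le2\|f\|_\infty R1$, dominated convergence shows that $s\mapsto G_s$ is $C^1$ with values in $L^1(\PP\otimes dp)$. By the assumption on $\gamma_\lambda$ and the uniform integrability of $(g_\lambda)$, almost surely
\[\int g_\lambda G_\tau\,dp\to\int e^{i\xi\cdot X}G_\tau(p)\,F_0(dX,dp)=\int e^{i\xi\cdot X}f(p)\,F_\tau(dX,dp).\]
So it is enough to show that~\eqref{eq:fiber} differs from $\int g_\lambda G_\tau$ by $o(1)$ in $L^1(\PP)$. By uniform integrability and linearity, we may assume that $|g_\lambda|\le1$.

Fix $M$. Set $g:=g_\lambda(p)1_{[-1,1]}(u)$ and, for $0\le s\le\tau$,
\[\rho_s:=U_{[0,s]}\,g\,(U^h_{[0,s]})^*,\qquad B_s:=G_{\tau-s}(p)\,\chi(H_0).\]
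By Lemma~\ref{lem:adapt}, $\rho_s$ is an $s$-adapted contraction. For $I=[s,s']\subset[0,\tau]$ with $|I|\le1$, cyclicity gives $\tr(\rho_{s'}B_{s'})=\tr(\rho_s(U_I^h)^*B_{s'}U_I)$. Combining~\eqref{eq:local} with Lemmas~\ref{lem:adapt} and~\ref{lem:kernel}, we obtain
\begin{multline*}
\limsup_{\lambda\downarrow0}\E\big|\tr(\rho_{s'}B_{s'})-\tr(\rho_sB_s)\big|\\
\le C|I|^\alpha+\big\|G_{\tau-s'}+|I|(\Lc+ih)G_{\tau-s'}-G_{\tau-s}\big\|_{L^1(\PP\otimes dp)}.
\end{multline*}
The right side is $o(|I|)$ as $|I|\downarrow0$, uniformly in $s$. Summing over a subdivision of $[0,\tau]$ and letting its mesh tend to zero, we conclude that
\begin{equation}\label{eq:final}
\lim_{\lambda\downarrow0}\E\big|\tr(\rho_\tau B_\tau)-\tr(\rho_0B_0)\big|=0.
\end{equation}

Since $\chi(H_0)g=g$, we have $\tr(\rho_0B_0)=\mu([-1,1])\int g_\lambda G_\tau$. On the other hand, $U_{[0,\tau]}=e^{itH_0}e^{-itH'}$ with $t=\lambda^{-2}\tau$, and similarly for $U^h_{[0,\tau]}$. Hence
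\[\tr(\rho_\tau B_\tau)=\int_{|E|\le1}g_\lambda(P)\big\langle e^{-it(H'+\lambda^2h(p))}\Omega,\ f(p)\chi(H_0)\,e^{-itH'}\Omega\big\rangle\,dP\,\mu(dE).\]
By~\eqref{eq:energy}, the factor $\chi(H_0)$ can be removed at cost $O(\lambda)$. By Lemma~\ref{lem:cut}, the quotient $\tr(\rho_\tau B_\tau)/\mu([-1,1])$ therefore differs from~\eqref{eq:fiber} by at most $C(\lambda+\tau/M)$, with $C$ independent of $M$. We let $\lambda\downarrow0$, using~\eqref{eq:final}, and then $M\uparrow\infty$. This completes the proof.\qed

\end{document}
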